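\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\newcommand{\inner}[3][]{\left\langle #2,#3\right\rangle_{#1}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\allowdisplaybreaks

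\title[Contactless rebound]{Contactless rebound and Hertz's law in fluid-structure interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a three-dimensional nonlinear visco-elastic ball, thrown against a wall through an incompressible Navier--Stokes fluid with no-slip boundary conditions, bounces back without touching the wall. The rebound persists as the viscosity of the fluid tends to zero at small Reynolds number. The solid carries a higher-gradient regularization acting on a short length, and the impact is slow. In this regime every weak solution follows Hertz's law of impact up to a small error, although no contact law is part of the model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1882 Hertz~\cite{Her82} computed the force with which a rigid plane pushes back an elastic ball, and deduced from it the course of an impact. The force grows like the power $3/2$ of the indentation, and the ball leaves with the speed with which it arrived.

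A surrounding viscous fluid that sticks to both surfaces appears to forbid this. The resistance of the film between a \emph{rigid} ball and a wall grows like the inverse of its thickness~\cite{Bre61}, and the ball never reaches the wall \cite{Hes04,Hil07,HT09}. In the Stokes approximation its height obeys $h''=-\nu D(h)h'$ with $D>0$. Hence it never turns around either, however small the viscosity $\nu$ is. Yet real balls do bounce in liquids~\cite{GLP02}.

In this work we show that elasticity alone resolves the discrepancy. We couple a \emph{bulk visco-elastic solid} to the \emph{incompressible Navier--Stokes equations} and prove that it performs a \emph{contactless rebound}, uniformly as $\nu\to0$. We also identify the motion, which is the one computed by Hertz.

That deformation can produce a rebound was predicted by Davis, Serayssol and Hinch~\cite{DSH86} from asymptotics and numerics for a lubrication model. Gravina, Schwarzacher, Sou\v{c}ek and T\r{u}ma~\cite{GSST22} asked for a rebound that survives the vanishing viscosity limit. They proved one for a reduced system of ordinary differential equations and conjectured that a qualitative change of shape is what makes it possible. For the coupled partial differential equations the evidence has been numerical \cite{GSST22,FST24,Ric26}, and we are not aware of an earlier proof.

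On the analytical side, Bene\v{s}ov\'a, Kampschulte and Schwarzacher~\cite{BKS24} constructed weak solutions for largely deforming bulk solids in a fluid up to the first collision. They named contact, and its possible prevention by the fluid, as open directions. Their method has been extended to collisions without a fluid~\cite{CGK24} and to slip conditions~\cite{CKS26}. Contact has been excluded for beams and plates, beginning with Grandmont and Hillairet~\cite{GH16}; see also \cite{BKLM,Liu26}. These results concern a fixed viscosity and do not address whether the structure moves away again.

The obstacle to a proof is \emph{adhesion}. An incompressible film pulls as well as it pushes, so the force on the solid has no sign. We overcome this in three steps.

\begin{enumerate}
\item[Sec.~\ref{sec:static}] {\bf Static contact through a vanishing film}: In the limit, the pressure is only known to be locally constant where the gap is open. This allows for suction and for trapped pockets of fluid. We show that one additional tangential derivative excludes both and leaves only Hertz's solution.

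\item[Sec.~\ref{sec:entropy}] {\bf An entropy estimate for the fluid film}: We gain this derivative, uniformly in the viscosity, by testing the coupled system with the curvature of the interface. The same estimate excludes contact. The entropy $\int 1/h$ comes from the theory of thin films~\cite{BF90}, and the test function in the fluid builds on that of~\cite{GH16}. Here it is matched to a bulk solid that deforms in all directions.

\item[Sec.~\ref{sec:impact}] {\bf The unsteady impact problem}: The impact lasts much longer than the relaxation of the solid. At most times the solid is therefore close to a static state, and the balance of momentum becomes Hertz's equation.
\end{enumerate}

\subsection{Setup}

The container is the half-space $\Omega=\{y\in\R^3:y_3>0\}$. The reference configuration $Q$ is the ball of radius $1/\kappa$ centered at $e_3/\kappa$, where $\kappa$ is small. The solid has density one and is described by its deformation $\eta(t):Q\to\Omega$. Its energy and dissipation potentials are
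\begin{align*}
E(\eta)&=\int_Q W(\nabla\eta)+\frac{\ell^{2k-2}}2\abs{\nabla^k\eta}^2dx,\\
R(\eta,b)&=\frac\theta2\int_Q\abs{\Sigma}^2+\ell^{2k-6}\abs{\nabla^{k-3}\Sigma}^2dx,\qquad \Sigma=\nabla b^T\nabla\eta+\nabla\eta^T\nabla b .
\end{align*}
Here $k\ge7$ is a fixed integer, $\ell\in(0,1]$ is an internal length and $\theta>0$. Both potentials are frame-indifferent. The fluid occupies $\Omega(t)=\Omega\setminus\eta(t,\overline Q)$ and satisfies
\[
\rho_f(\partial_tu+[\nabla u]u)=\nu\Delta u-\nabla p,\qquad\diver u=0 .
\]
It adheres to the wall and to the solid, and the tractions balance at the interface. There are no external forces.

We start with an undeformed ball at height $\kappa Y_0>0$ that moves towards the wall:
\begin{equation}\label{eq:initial}
\eta(0)=\id+\kappa Y_0e_3,\qquad\partial_t\eta(0)=-\kappa^{5/2}e_3,\qquad\rho_f\norm[\Omega(0)]{u_0}^2\le\kappa^2,
\end{equation}
where $u_0$ is the initial fluid velocity. The unit of length is chosen so that the contact radius in Hertz's theory is of order one. The indentation is then of order $\kappa$ and the duration of the impact is of order
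\[
T:=\kappa^{-3/2}.
\]

\subsection{Main result}

As in~\cite{BKS24}, the velocity is extended into the solid, and the coupling is encoded in the test functions. We write $e(u)$ for the symmetric part of $\nabla u$.

\begin{definition}\label{def:weak}
A \emph{weak solution} on $[0,t_*]$ is a pair
\begin{align*}
\eta&\in L^\infty(0,t_*;H^k(Q))\cap H^1(0,t_*;H^{k-2}(Q)),\\
u&\in L^\infty(0,t_*;L^2(\Omega))\cap L^2(0,t_*;H^1_0(\Omega))
\end{align*}
with the following properties. The deformation takes its initial value, and each $\eta(t)$ is an orientation preserving embedding of $\overline Q$ into $\Omega$. Moreover $u\circ\eta=\partial_t\eta$ in $Q$ and $\diver u=0$ in $\Omega(t)$.

A \emph{test pair} consists of $\phi\in L^2(H^k(Q))\cap H^1(H^1(Q))$ and $\xi\in L^\infty(H^1_0(\Omega))$ such that $\xi\circ\eta=\phi$, and such that $\diver\xi=0$ and $\partial_t\xi\in L^2$ in the fluid region. For almost all $t$ and all test pairs we require
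\begin{multline}\label{eq:weak}
\Big[\inner[Q]{\partial_t\eta}{\phi}+\rho_f\inner[\Omega(\cdot)]{u}{\xi}\Big]_0^t+\int_0^t\inner{DE(\eta)+D_2R(\eta,\partial_t\eta)}{\phi}+2\nu\inner[\Omega(\cdot)]{e(u)}{e(\xi)}\\
=\int_0^t\inner[Q]{\partial_t\eta}{\partial_t\phi}+\rho_f\inner[\Omega(\cdot)]{u}{\partial_t\xi+[\nabla\xi]u},
\end{multline}
with the initial velocities inserted at time $0$. Finally, for almost all $t$,
\begin{equation}\label{eq:energy}
\Big[E(\eta)+\tfrac12\norm[Q]{\partial_t\eta}^2+\tfrac{\rho_f}2\norm[\Omega(\cdot)]{u}^2\Big]_0^t+\int_0^t2R(\eta,\partial_t\eta)+2\nu\norm[\Omega(\cdot)]{e(u)}^2\le0 .
\end{equation}
\end{definition}

We measure the displacement of the center of mass and the distance to the wall in the units of the impact:
\[
Y(s):=\frac1{\kappa\abs Q}\int_Q\big(\eta_3(sT,x)-x_3\big)\,dx,\qquad \delta(s):=\frac1\kappa\dist\big(\eta(sT,Q),\partial\Omega\big).
\]
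Let $E^*$ be the contact modulus defined in Assumption~\ref{ass:W}. \emph{Hertz's trajectory} is the solution of
\begin{equation}\label{eq:hertz}
\pi Y_H''=E^*(Y_H)_-^{3/2},\qquad Y_H(0)=Y_0,\quad Y_H'(0)=-1 .
\end{equation}
It conserves $\frac\pi2(Y_H')^2+\frac25E^*(Y_H)_-^{5/2}$. So it enters $\{Y<0\}$, leaves it after a finite time, and from then on has velocity $+1$.

\begin{theorem}[Contactless rebound]\label{thm:main}
Let Assumption~\ref{ass:W} hold and let $Y_0,L,\epsilon>0$. There is $\ell_0>0$ such that for all $\ell\in(0,\ell_0]$ and $\theta>0$ there is $\kappa_0>0$, and for all $\kappa\in(0,\kappa_0]$ there is $\nu_0>0$, with the following property. If
\[
0<\nu\le\nu_0\qquad\text{and}\qquad0<\rho_f\le\nu_0\,\nu,
\]
then a weak solution with the data \eqref{eq:initial} exists on $[0,LT]$. Every such solution satisfies
\begin{enumerate}
\item $\delta(s)\ge e^{-1/\nu}$ for all $s\in[0,L]$,
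\item $\norm[W^{1,\infty}(0,L)]{Y-Y_H}\le\epsilon$,
\item $\int_0^L\abs{\delta-(Y_H)_+}\,ds\le\epsilon$.
\end{enumerate}
\end{theorem}

Thus, for $L$ large, the ball approaches the wall, does not touch it, and moves away with at least $1-\epsilon$ times its initial speed. The solid and its initial data are fixed before the viscosity is chosen. The rebound therefore survives the limit $\nu\to0$ with $\rho_f\le\nu_0\nu$. The solutions need not be symmetric.

\subsection{Mechanical and analytical restrictions}

\begin{assumption}[Stored energy]\label{ass:W}
The function $W\ge0$ is smooth and frame-indifferent on $\{\det F>0\}$, and $W(I)=0$. The tensor $\cC=D^2W(I)$ is positive definite on symmetric matrices and isotropic, that is, $\cC F=\mu(F+F^T)+\lambda(\tr F)I$. We put $E^*=4\mu(\lambda+\mu)/(\lambda+2\mu)$.
\end{assumption}

The Saint Venant--Kirchhoff energy is an example, also with an added term that penalizes compression and is stress-free at $I$. The assumption implies $W(F)\ge c\abs{F^TF-I}^2$ near $I$.

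The smallness of $\ell$ means that the regularization acts well below the contact radius. The smallness of $\kappa$ means that the contact radius is small compared with the ball, which is Hertz's own hypothesis. Since $\theta$ is chosen after $\ell$, a change of units shows that the theorem applies to \emph{any given material} of this class, for sufficiently large balls and suitable speeds. The conditions on the fluid describe a large Stokes number at a small Reynolds number, as in~\cite{DSH86}.

\subsection{Outlook}

We record what the theorem does not cover.

\smallskip\noindent\textbf{Weaker regularizations:} Terms of high order appear in~\cite{BKS24} only as an intermediate approximation. We keep them, although they leave no trace in \eqref{eq:hertz}. Our proof does not reach the second-gradient model of that paper.

\smallskip\noindent\textbf{Large Reynolds numbers:} We do not treat $\nu\to0$ at fixed $\rho_f$. This would contain the inviscid limit with no-slip walls.

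\smallskip\noindent\textbf{Other shapes and rates:} Proposition~\ref{prop:rigid} uses rotational symmetry. The thresholds $\ell_0$ and $\kappa_0$ come from compactness and are not explicit.

\subsection{Notation}

We write $x=(x',x_3)$, and likewise for vector fields. The disc of radius $r$ about the origin of $\R^2$ is $B_r$, and $Y_\pm=\max(\pm Y,0)$. A set as a subscript denotes the $L^2$ norm or product on that set. We use the bilinear form
\[
a_\ell(v,\phi):=\int\cC\nabla v:\nabla\phi+\ell^{2k-2}\nabla^kv:\nabla^k\phi\,dx,
\]
where the integral is taken over $\Omega$ or over $Q$, according to the domain of $v$. Hertz's force is $F_H(Y):=\frac43E^*Y_-^{3/2}$.

\section{Static contact through a vanishing film}\label{sec:static}

In this section the solid is a linearly elastic half-space with a parabolic profile. All that is left of the fluid is a pressure, which is constant on each component of the open gap.

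\begin{definition}\label{def:equi}
Let $C_0>0$ and $\ell\in[0,1]$. An \emph{$\ell$-equilibrium} is a pair $(Y,v)\in\R\times L^6(\Omega;\R^3)$ with the following properties.
\begin{enumerate}
\item $\abs Y+\norm[\Omega]{\nabla v}+\ell^{k-1}\norm[\Omega]{\nabla^kv}\le C_0$, and $G(v):=\sum_{i=1}^2a_0(\partial_iv,\partial_iv)<\infty$.
\item The gap $H(x'):=Y+\frac12\abs{x'}^2+v_3(x',0)$ is non-negative.
\item There is a compactly supported distribution $p$ on $\R^2$ such that $\nabla p=0$ in $\{H>0\}$ and
\[
a_\ell(v,\phi)=\inner{p}{\phi_3(\cdot,0)}\qquad\text{for all }\phi\in C_c^\infty(\R^3;\R^3).
\]
\end{enumerate}
\end{definition}

No sign is imposed on $p$. The goal of this section is the following result.

\begin{theorem}[Hertz's force]\label{thm:static}
For all $C_0,\epsilon>0$ there is $\ell_0>0$ such that every $\ell$-equilibrium with $\ell\le\ell_0$ satisfies
\[
\abs{\inner p1-F_H(Y)}+\abs{\min H-Y_+}\le\epsilon\,(1+G(v)).
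\]
\end{theorem}

\subsection{Preliminary analysis}

Put $f=v_3(\cdot,0)$. By Korn's inequality and the trace theorem, $f\in\dot H^{1/2}(\R^2)$ and $\nabla f\in H^{1/2}(\R^2)$, with
\begin{equation}\label{eq:trace}
\norm[L^4]{f}\le CC_0,\qquad\norm[L^4]{\nabla f}\le CG(v)^{1/2},\qquad\norm[L^\infty]{f}\le C\norm[L^4]{f}^{1/2}\norm[L^4]{\nabla f}^{1/2}.
\end{equation}
In particular $H$ is continuous and $Z:=\{H=0\}$ is compact.

For $\ell=0$ we use two classical formulas \cite[Chapters 3 and 4]{Joh85}. The first is Boussinesq's:
\begin{equation}\label{eq:bouss}
f=\frac1{\pi E^*}\,p*\frac1{\abs{\,\cdot\,}},\qquad\text{equivalently}\qquad\hat f(\zeta)=\frac{2\hat p(\zeta)}{E^*\abs\zeta}.
\end{equation}
It shows that $p\in H^{1/2}(\R^2)$. The second is Hertz's: the pressure
\[
p_\alpha=\frac{2E^*}\pi\big(\alpha^2-\abs{x'}^2\big)_+^{1/2}\in H^{1/2}(\R^2)
\]
has total mass $\frac43E^*\alpha^3$, and its displacement $f_\alpha$ equals $\alpha^2-\frac12\abs{x'}^2$ on $B_\alpha$.

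\begin{lemma}[Orthogonality]\label{lem:orth}
Consider a $0$-equilibrium. If $g\in H^{1/2}_{\rm loc}(\R^2)$ satisfies $\abs g\le C\abs{\nabla H}$ near $Z$, then $\inner{\partial_jp}{g}=0$ for $j=1,2$.
\end{lemma}

\begin{proof}
Let $B$ be a disc of radius $2r\le1$ about a point $z\in Z$, and let $m$ be the mean of $\nabla H$ over $B$. Morrey's inequality and the embedding $H^{1/2}\subset L^4$ give
\[
\abs{H(x')-m\cdot(x'-z)}\le Cr^{1/2}\norm[L^4(B)]{\nabla H-m}\le Cr^{1/2}[\nabla H]_{H^{1/2}(B)}\qquad\text{on }B.
\]
Take $x'=z-rm/\abs m$ and use $H\ge0$. This bounds $\abs m$ by $Cr^{-1/2}[\nabla H]_{H^{1/2}(B)}$, and therefore $\int_B\abs{\nabla H}^2\le Cr[\nabla H]^2_{H^{1/2}(B)}$.

Cover the $r$-neighborhood $Z_r$ of $Z$ by such discs with bounded overlap. The sum of the squared seminorms involves only pairs of points at distance at most $4r$, so it tends to zero with $r$. Hence $\norm[Z_r]{g}=o(r^{1/2})$.

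The distribution $\partial_jp\in H^{-1/2}$ is supported in $Z$. Its mollification at scale $r$ is supported in $Z_r$ and has $L^2$ norm at most $Cr^{-1/2}$. Pairing it with $g$ and letting $r\to0$ proves the claim.
\end{proof}

\begin{proposition}[No suction and no pockets]\label{prop:rigid}
Every $0$-equilibrium satisfies $\inner p1=F_H(Y)$ and $\min H=Y_+$.
\end{proposition}

\begin{proof}
We first show that $H$ is radial. Let $\partial_\vartheta=x_1\partial_2-x_2\partial_1$. Since $\partial_\vartheta f=\partial_\vartheta H$, Lemma~\ref{lem:orth} gives $\inner{\partial_\vartheta p}{\partial_\vartheta f}=0$. The convolution in \eqref{eq:bouss} commutes with $\partial_\vartheta$, so this pairing is a positive multiple of $\norm[\dot H^{-1/2}]{\partial_\vartheta p}^2$. Hence $p$, $f$ and $H$ are radial.

Next we show that $H$ is radially non-decreasing. Extend $f$ harmonically to $\Omega$ by the convolution in \eqref{eq:bouss}, and put $g=x_1+\partial_1f$. This function is harmonic, is in $H^1$ on bounded subsets of $\Omega$, and is odd in $x_1$. On $\partial\Omega$ we have $g=\partial_1H$ and $-\partial_3g=\frac2{E^*}\partial_1p$.

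For large $\abs x$ we have $\abs{\partial_1f}\le C\abs{x_1}\abs x^{-3}$. Therefore $g_*:=\min(g,0)\,\chi_{\{x_1>0\}}$ belongs to $H^1(\Omega)$ and has bounded support. By Green's formula and Lemma~\ref{lem:orth},
\[
\int_\Omega\abs{\nabla g_*}^2=\int_\Omega\nabla g\cdot\nabla g_*=\frac2{E^*}\inner{\partial_1p}{g_*}=0 .
\]
So $\partial_1H\ge0$ where $x_1>0$. It follows that $Z$ is empty, a point, or a disc $\overline{B_\alpha}$, and that $p$ vanishes outside $Z$.

In the first two cases $p=0$ and $f=0$. Then $Y=\min H\ge0$, and the claim holds.

In the last case $\partial_j(f-f_\alpha)$ vanishes on $B_\alpha$, while $\partial_j(p-p_\alpha)\in H^{-1/2}$ is supported in $\overline{B_\alpha}$. Approximating the latter by dilations supported in $B_\alpha$, we see that their pairing is zero. By \eqref{eq:bouss} this forces $p=p_\alpha$. Now $H=0$ on $B_\alpha$ gives $Y=-\alpha^2$, and so $\inner p1=\frac43E^*\alpha^3=F_H(Y)$.
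\end{proof}

\subsection{Proof of Theorem~\ref{thm:static}}

By \eqref{eq:trace}, $\norm[L^\infty]f\le C(1+G(v))^{1/4}$. So $H>0$, and hence $p=0$, outside a disc of radius $r=C(1+G(v))^{1/8}\ge1$. Testing with $e_3$ times a cutoff at scale $r$ gives $\abs{\inner p1}\le Cr^{1/2}$. The left-hand side of the asserted inequality is thus at most $C(1+G(v))^{1/4}$. This settles all equilibria with $G(v)\ge M$, for some $M=M(C_0,\epsilon)$.

Suppose that the inequality fails for $\ell_n$-equilibria with $\ell_n\to0$ and $G(v_n)\le M$. Along a subsequence, $Y_n\to Y$ and $\nabla v_n\rightharpoonup\nabla v$, and by \eqref{eq:trace} $H_n\to H$ locally uniformly. The term of order $k$ in $a_{\ell_n}(v_n,\phi)$ is $O(\ell_n^{k-1})$. Hence the $p_n$, which are supported in a fixed disc, converge as distributions, and $(Y,v)$ is a $0$-equilibrium. Both $\inner{p_n}1$ and $\min H_n$ pass to the limit. This contradicts Proposition~\ref{prop:rigid}. \qed

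\section{An entropy estimate for the fluid film}\label{sec:entropy}

We now prove the bound on $G$ that Theorem~\ref{thm:static} requires. Throughout this section, $(\eta,u)$ is a weak solution with the data \eqref{eq:initial} on $[0,t_*]$, where $t_*\le LT$.

Constants $C$ depend only on $W,k,Y_0,L$. Constants $C_\ell$ may also depend on $\ell,\theta$, and constants $C_\kappa$ also on $\kappa$. None of them depends on $t_*,\nu,\rho_f$ or the solution. We take $\kappa$ small in terms of $\ell$ and $\theta$, and $\rho_f\le\nu\le1$. The letter $\omega$ stands for any quantity bounded by
\[
C_\kappa\big(\nu^{1/2}+(\rho_f/\nu)^{3/4}\big).
\]
Finitely many such bounds occur, and we choose $\nu_0$ so that each of them is at most $\kappa$.

Write $\eta=\id+\kappa w$. The vector fields
\[
L_i=(1-\kappa x_3)\partial_i+\kappa x_i\partial_3,\qquad i=1,2,
\]
generate rotations of $Q$ about its center. Near the origin they are close to $\partial_1$ and $\partial_2$. We put
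\[
\Lambda=-L_1^2-L_2^2,\qquad G(t)=\sum_{i=1}^2a_\ell(L_iw,L_iw).
\]

\begin{theorem}[Entropy estimate]\label{thm:entropy}
Let $S$ be the entropy of the film, defined in \eqref{eq:S} below. Then
\[
\sup_{[0,t_*]}S+\int_0^{t_*}G\,dt\le CT,\qquad\dist(\eta(t,Q),\partial\Omega)\ge\kappa e^{-1/\nu}\quad\text{on }[0,t_*].
\]
\end{theorem}

It is essential that the constant $C$ depends neither on $\nu$ nor on $\ell$.

\subsection{Preliminary analysis}

Let $\bar w$ be the $L^2(Q)$ projection of $w$ onto the infinitesimal rigid motions, and let $v=w-\bar w$. We also put
\[
N(t)=\norm[H^{k-3}(Q)]{\nabla\partial_tw}+\norm[L^6(Q)]{\partial_tw},\qquad\cD(t)=\nu\kappa^{-2}\norm[\Omega]{\nabla u}^2 .
\]
The embedding and interpolation constants of $Q$ are uniform in $\kappa$. By scaling,
\begin{equation}\label{eq:korn}
\norm[Q]{\nabla b}+\norm[L^6(Q)]b\le C\norm[Q]{e(b)}+C\kappa\norm[Q]b,
\end{equation}
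and the last term can be dropped if $b$ is orthogonal to the rigid motions.

\begin{lemma}[A-priori estimates]\label{lem:apriori}
We have
\begin{gather*}
\norm[Q]{\partial_tw}+\norm[L^\infty]{\bar w}+\kappa^{-1}\abs{\nabla\bar w}+\norm[Q]{\nabla v}+\norm[L^6]v+\ell^{k-1}\norm[Q]{\nabla^kv}\le C,\\
\norm[H^{k-1}]{\nabla v}+\norm[C^{k-2}]w\le C_\ell,\qquad\int_0^{t_*}N^2+\cD\,dt\le C_\ell,\qquad\rho_f\norm[\Omega]u^2\le C\kappa^2 .
\end{gather*}
\end{lemma}

\begin{proof}
The initial energy is at most $C\kappa^2$. So \eqref{eq:energy} bounds $\partial_tw$, $\ell^{k-1}\nabla^kw$ and $\rho_f^{1/2}u$ in $L^2$ as claimed. Integration in time gives $\norm[Q]w\le CT\le C\abs Q^{1/2}$, and the bounds on $\bar w$ follow.

Let $c_0$ be a small constant depending on $W$ and on \eqref{eq:korn}. As long as $\kappa\norm[L^\infty]{\nabla w}\le c_0$, the elastic energy controls $e(w)+\frac\kappa2\nabla w^T\nabla w$ in $L^2$. Thus
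\[
\norm[Q]{\nabla v}\le C\norm[Q]{e(w)}\le C+C\kappa^{3/2}+C(c_0+\kappa^2)\norm[Q]{\nabla v},
\]
and the last term can be absorbed. Interpolation and embedding now give the bounds on $\norm[H^{k-1}]{\nabla v}$ and $\norm[C^{k-2}]w$. In particular $\kappa\norm[L^\infty]{\nabla w}\le c_0/2$ for small $\kappa$. By continuity these bounds hold on all of $[0,t_*]$.

For $b=\partial_t\eta$, the tensor $\Sigma/\kappa$ differs from $2e(\partial_tw)$ by at most $C_\ell\kappa N$ in $H^{k-3}$. Second derivatives of a vector field are linear combinations of first derivatives of its symmetric gradient. Together with \eqref{eq:korn}, this gives $N^2\le C_\ell\kappa^{-2}R+C\kappa^2$, which bounds $\int N^2$. Finally,
\[
\norm[\Omega]{\nabla u}^2\le2\norm[\Omega]{e(u)}^2\le2\norm[\Omega(t)]{e(u)}^2+C\kappa^2N^2
\]
bounds $\int\cD$.
\end{proof}

For later use we note that
\begin{equation}\label{eq:small}
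\norm[Q]{\nabla w}\le C\kappa^{-1/2},\qquad\norm[C^3]{\partial_tw}\le CN,\qquad\int_0^{t_*}N+\cD^{1/2}\,dt\le C_\ell T^{1/2}=C_\ell\kappa^{-3/4}.
\end{equation}

\subsubsection*{The geometry of the film}

Use a linear extension operator to extend $w$ to a field $\tilde w$ on $\R^3$, supported within distance one of $Q$, with $\norm[C^2]{\tilde w}\le C_\ell$ and $\norm[C^2]{\partial_t\tilde w}\le CN$. Then $\tilde\eta=\id+\kappa\tilde w$ is a diffeomorphism of $\R^3$. Fix $\varrho=\varrho(\ell,\theta)$ with $\varrho^2\ge8(1+\sup\abs{\tilde w})$.

The lower half of $\partial Q$ is the graph of a function $\beta$, and $\beta/\kappa\to\frac12\abs{x'}^2$ smoothly on bounded sets as $\kappa\to0$. Let $\Gamma_r$ be the part of this graph over $B_r$. Over $B_{9\varrho}$, the lower boundary of the deformed solid is the graph of a function $h=\kappa H>0$, where
\begin{equation}\label{eq:gap}
H\circ\eta'=\beta/\kappa+w_3 .
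\end{equation}
We call the region under this graph the \emph{film}. By the choice of $\varrho$, we have $H\ge1$ outside $B_\varrho$. The minimum of $H$ is attained in $B_\varrho$ and equals $\kappa^{-1}\dist(\eta(Q),\partial\Omega)$. Moreover, on $B_{8\varrho}$,
\begin{equation}\label{eq:glaeser}
\norm[C^5]H\le C_\ell,\qquad\norm[C^2]{\partial_tH}\le C_\ell N,\qquad\abs{\nabla H}^2\le C_\ell H .
\end{equation}
The last inequality follows from Taylor's formula and $H\ge0$. We define
\begin{equation}\label{eq:S}
S(t):=\frac\nu{\kappa^2}\int_{B_{5\varrho}}\frac{dy'}{h(t,y')} .
\end{equation}

Let $j=\int_0^hu'\,dy_3$ be the flux in the film and let $U=u'(\cdot,h)$ be the horizontal velocity of the interface. Then
\begin{equation}\label{eq:mass}
\partial_th+\diver j=0,\qquad\norm[C^1]U\le C\kappa N .
\end{equation}

On $Q\cap\{\abs x<10\varrho\}$, let $\sD_1,\sD_2$ be the linear combinations of $L_1,L_2$ with $\sD_i\eta_m=\delta_{im}$ for $m=1,2$. On the interface they are the derivatives with respect to $y_1,y_2$. We have $L_i\eta_m=\delta_{im}+\kappa(L_iw_m-x_3\delta_{im})$ for $m=1,2$, and $L_i\eta_3=\kappa(x_i+L_iw_3)$. Therefore, summing over repeated indices,
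\begin{equation}\label{eq:D}
\sD_i=(\delta_{im}+\kappa b_{im})L_m,\qquad\sD_i\eta_3=\kappa(\delta_{im}+\kappa b_{im})(x_m+L_mw_3).
\end{equation}
Here the $b_{im}$ are smooth functions of $x$ and $Lw=(L_1w,L_2w)$, with bounds that are uniform in $\kappa$.

\subsubsection*{The reduced equation}

For a field $\xi$ in the fluid region, put
\[
\cF(\xi):=\frac{\rho_f}\kappa\Big[\inner[\Omega(\cdot)]u\xi\Big]_0^t+\frac1\kappa\int_0^t\nu\inner[\Omega(\cdot)]{\nabla u}{\nabla\xi}-\rho_f\inner[\Omega(\cdot)]{u}{\partial_t\xi+[\nabla\xi]u}.
\]
Then every test pair satisfies
\begin{multline}\label{eq:reduced}
\Big|\Big[\inner[Q]{\partial_tw}\phi\Big]_0^t+\int_0^ta_\ell(w,\phi)-\inner[Q]{\partial_tw}{\partial_t\phi}\;+\cF(\xi)\Big|\\
\le C_\ell\int_0^t(N+\kappa^{1/2})\norm[H^{k-3}]{\nabla\phi}.
\end{multline}
To see this, divide \eqref{eq:weak} by $\kappa$. The difference $\kappa^{-1}DW(I+\kappa\nabla w)-\cC\nabla w$ is $O(\kappa\abs{\nabla w}^2)$, so its $L^2$ norm is at most $C_\ell\kappa^{1/2}$. The viscous stress of the solid contributes at most $C_\ell N\norm[H^{k-3}]{\nabla\phi}$. Finally, $\int_\Omega\nabla u^T:\nabla\xi-\diver u\diver\xi=0$. So replacing $2e(u):e(\xi)$ by $\nabla u:\nabla\xi$ in the fluid produces an integral over the solid, and this contributes at most $C\nu N\norm[Q]{\nabla\phi}$.

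\subsubsection*{Two extensions into the fluid}

The first extension shows that the fluid has no effect away from the narrow part of the film.

\begin{lemma}[Outer test functions]\label{lem:outer}
Let $g\in H^1(0,t;H^{1/2}(\partial Q))$ vanish on $\Gamma_{2\varrho}$. Then there is a solenoidal field $\xi$ in the fluid, with the regularity required of test pairs, such that $\xi=0$ on $\partial\Omega$, $\xi\circ\eta=g$ on $\partial Q$, and
\[
\abs{\cF(\xi)}\le\omega\big(\norm[L^\infty(H^{1/2})]g+\norm[L^2(H^{1/2})]{\partial_tg}\big).
\]
\end{lemma}

\begin{proof}
Let $D=\{x\notin\overline Q:x_3>\kappa\varrho^2\}$. Then $\tilde\eta(t,D)\subset\Omega(t)$, and $D$ depends neither on time nor on $\nu$.

There is a bounded linear operator $\mathcal B$ that extends data in $H^{1/2}(\partial Q)$ vanishing on $\Gamma_{2\varrho}$ to solenoidal fields in $H^1(D)$ vanishing on $\{x_3=\kappa\varrho^2\}$. Indeed, put $z=x-e_3/\kappa$. First remove the total flux with a multiple of the solenoidal field $b(z/\abs z)z/\abs z^3$, where $b\ge0$ is a bump function on the upper hemisphere. Then use Bogovski\u{\i}'s operator \cite[Theorem III.3.1]{Gal11} on the bounded Lipschitz domain $D\cap\{\abs z<2/\kappa\}$.

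Define $\xi$ by the Piola transform
\[
\xi\circ\tilde\eta=(\det\nabla\tilde\eta)^{-1}\nabla\tilde\eta\;\mathcal B\big((\cof\nabla\eta)^Tg\big)\quad\text{in }D,
\]
and by zero in the rest of the fluid. It has the required traces, and
\[
\norm[H^1]\xi\le C_\kappa\norm[H^{1/2}]g,\qquad\norm[L^2]{\partial_t\xi}\le C_\kappa\big(\norm[H^{1/2}]{\partial_tg}+N\norm[H^{1/2}]g\big).
\]
By Lemma~\ref{lem:apriori}, we have $\nu\int\norm[\Omega]{\nabla u}\le C_\kappa\nu^{1/2}$ and $\rho_f\norm[\Omega]u\le C\rho_f^{1/2}$. For the convective term we use
\[
\rho_f\int\norm[L^4]u^2\le C\rho_f\int\norm[\Omega]u^{1/2}\norm[\Omega]{\nabla u}^{3/2}\le C_\kappa(\rho_f/\nu)^{3/4}. \qedhere
\]
\end{proof}

The second extension has a prescribed flux $q$ and a prescribed sliding velocity $\psi$ in the film.

\begin{lemma}[Test functions in the film]\label{lem:film}
Let $q,\psi$ be time-dependent vector fields on $\R^2$, supported in $B_{5\varrho}$. Assume that
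\[
\norm[C^2]q+\norm[C^2]\psi\le M,\qquad\norm[C^1]{\partial_tq}+\norm[C^1]{\partial_t\psi}\le M(1+N),\qquad\abs q\le M\sqrt H .
\]
Then there is a solenoidal field $\xi$, supported in the film, which vanishes on the wall, equals $(\psi,-\diver q+\psi\cdot\nabla h)$ on the graph of $h$, and satisfies
\begin{equation}\label{eq:film}
\Big|\cF(\xi)-\frac\nu\kappa\int_0^t\!\!\int\Big(\frac{12j}{h^3}-\frac{6U}{h^2}\Big)\cdot q\,dy'\Big|\le C_\ell M\kappa\int_0^t\sqrt{\cD S}+\omega M .
\end{equation}
\end{lemma}

\begin{proof}
Put $\sigma=y_3/h$, $P(\sigma)=3\sigma^2-2\sigma^3$, and
\[
\Psi=q\,P(\sigma)+h\psi\,(\sigma^3-\sigma^2),\qquad\xi=(\partial_3\Psi,-\diver_{y'}\Psi).
\]
This field is solenoidal and has the stated boundary values.

By \eqref{eq:glaeser} we have $\abs{\nabla_{y'}\sigma}\le C_\ell H^{-1/2}$, $\abs{\nabla^2_{y'}\sigma}\le C_\ell H^{-1}$ and $\abs{\partial_t\sigma}\le C_\ell NH^{-1}$. Since $\abs q\le M\sqrt H$, differentiation gives
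\begin{gather*}
\abs{\nabla\xi-h^{-2}P''(\sigma)\,(q,0)\otimes e_3}\le C_\ell Mh^{-1},\\
\abs\xi\le C_\kappa Mh^{-1/2},\qquad\abs{\nabla\xi}\le C_\kappa Mh^{-2},\qquad\abs{\partial_t\xi}\le C_\kappa M(1+N)h^{-3/2}.
\end{gather*}

We begin with the viscous term. An integration by parts in $y_3$ yields
\[
\int_0^h\partial_3u'\,\frac{P''(\sigma)}{h^2}\,dy_3=\frac{12j}{h^3}-\frac{6U}{h^2},
\]
which is the leading term in \eqref{eq:film}. At each time, the rest of $\nabla\xi$ contributes at most
\[
C_\ell M\frac\nu\kappa\norm[\Omega]{\nabla u}\Big(\int_{B_{5\varrho}}\frac{dy'}h\Big)^{1/2}=C_\ell M\kappa\sqrt{\cD S}.
\]

For the inertial terms we use $\int_0^h\abs u^2dy_3\le h^2\int_0^h\abs{\partial_3u}^2dy_3$. It gives
\[
\int\abs u^2\abs{\nabla\xi}\,dy\le C_\kappa M\norm[\Omega]{\nabla u}^2,\qquad\int\abs u\abs{\partial_t\xi}\,dy\le C_\kappa M(1+N)\norm[\Omega]{\nabla u}.
\]
Moreover $\norm[L^2]\xi\le C_\kappa M$. So these terms contribute at most $C_\kappa M(\rho_f/\nu+\rho_f\nu^{-1/2}+\rho_f^{1/2})$, which is of the form $\omega M$.
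\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}

\subsubsection*{Step 1: Qualitative tangential regularity}

We claim that $L_iL_mw\in L^2(0,t_*;H^k(Q))$. In this step only, constants may depend on the solution and on all parameters.

The solid has a positive distance to the wall on $[0,t_*]$. So we may add a thin collar around all of $\partial Q$ to the domain $D$ in Lemma~\ref{lem:outer}, and then extend arbitrary boundary data. By \eqref{eq:reduced}, every $\phi\in L^2(H^k)\cap H^1(H^1)$ satisfies
\[
\Big|\int_0^{t_*}\inner[Q]{\nabla^kw}{\nabla^k\phi}\Big|\le c\big(\norm[L^2(H^{k-2})]\phi+\norm[H^1(H^1)]\phi\big).
\]

Let $\Delta_{S}$ be the angular Laplacian about the center of $Q$, and let $\Pi_n$ be the projection onto spherical harmonics of degree at most $n$. Both act componentwise and are symmetric with respect to $\inner[Q]{\nabla^m\cdot}{\nabla^m\cdot}$ for every $m$. Take $\phi=\Pi_n\Delta_S^2w$. Its norm in $H^1(H^1)$ is bounded uniformly in $n$, because $k-2\ge5$. We obtain
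\[
\norm[L^2(H^k)]{\Pi_n\Delta_Sw}^2\le c\big(1+\norm[L^2(H^k)]{\Pi_n\Delta_Sw}\big).
\]
Hence $\Delta_Sw\in L^2(H^k)$. The three generators of the rotations are skew-symmetric and commute with the sum of their squares, which is $\Delta_S$. The claim follows.

\subsubsection*{Step 2: The test pair}

Take $\chi\in C_c^\infty(B_{5\varrho};[0,1])$ with $\chi=1$ on $B_{4\varrho}$. Apply Lemma~\ref{lem:film} with
\[
q=\chi\nabla H,\qquad\psi=\chi\,(\Lambda w')\circ(\eta')^{-1},
\]
where $\eta'$ is inverted on $\Gamma_{10\varrho}$. By \eqref{eq:small} and \eqref{eq:glaeser} its hypotheses hold with $M=C_\ell$. Call the resulting field $\xi_1$. On $\Gamma_{3\varrho}$, we find from \eqref{eq:D} that
\[
\xi_1\circ\eta=\big(\Lambda w',\,-\kappa^{-1}\sD_i\sD_i\eta_3+\Lambda w_i\,\sD_i\eta_3\big)=\Lambda w-2e_3+\kappa\Theta,
\]
where $i$ is summed over $1,2$ and
\[
\Theta=c^{im}(x,Lw)\,L_iL_mw+c^0(x,Lw).
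\]
The coefficients are smooth, with bounds uniform in $\kappa$. After multiplying them by a cutoff that equals one near $\Gamma_{3\varrho}$, we may assume that they vanish for $\abs x\ge5\varrho$. Now set
\[
\phi=\Lambda w-2e_3+\kappa\Theta\quad\text{in }Q .
\]
By Step~1 and the product rule, $\phi\in L^2(H^k)\cap H^1(H^1)$. Lemma~\ref{lem:apriori} gives
\begin{equation}\label{eq:phi}
\norm[Q]{\phi+2e_3}+\norm[H^{k-3}]{\nabla\phi}\le C_\ell,\qquad\norm[H^1]{\partial_t\phi}\le C_\ell N .
\end{equation}

The difference $g=\phi-\xi_1\circ\eta$ vanishes on $\Gamma_{3\varrho}$, and its norm in $H^1(H^{1/2}(\partial Q))$ is at most $C_\kappa$. Let $\xi_2$ be its extension from Lemma~\ref{lem:outer}. Then $\xi=\xi_1+\xi_2$, continued by $\phi\circ\eta^{-1}$ in the solid, forms a test pair with $\phi$. Moreover $\abs{\cF(\xi_2)}\le\omega$.

\subsubsection*{Step 3: The terms of the fluid}

Since $q=\chi\nabla h/\kappa$, the leading term in \eqref{eq:film} is the time integral of
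\begin{align*}
\frac{6\nu}{\kappa^2}\int\chi\big(U\cdot\nabla h^{-1}-j\cdot\nabla h^{-2}\big)\,dy'
=\frac{6\nu}{\kappa^2}\bigg(&\frac d{dt}\int\frac\chi h\,dy'-\int\frac{\chi\diver U}h\,dy'\\
&+\int\Big(\frac j{h^2}-\frac Uh\Big)\cdot\nabla\chi\,dy'\bigg).
\end{align*}
Here we used \eqref{eq:mass}. We have $h\ge\kappa$ wherever $\chi\ne1$. So the last integral contributes at most $\omega$, and $\nu\kappa^{-2}\int\chi/h$ differs from $S$ by at most $\omega$. Also $S(0)\le\omega$. The middle integral contributes at most $C\kappa\int NS$.

Let $S_*=\sup_{[0,t_*]}S$, which is finite. By \eqref{eq:small},
\begin{equation}\label{eq:fluidpart}
\cF(\xi)\ge6S(t)-C_\ell\kappa^{1/4}(1+S_*)-\omega .
\end{equation}

\subsubsection*{Step 4: The terms of the solid}

Rotations preserve $\inner[Q]{\nabla^k\cdot}{\nabla^k\cdot}$, so
\[
\inner[Q]{\nabla^kw}{\nabla^k\Lambda w}=\sum_i\norm[Q]{\nabla^kL_iw}^2 .
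\]
The fields $L_i$ are solenoidal and tangent to $\partial Q$, and the commutator $[\nabla,L_i]$ is $\kappa$ times a constant linear map of the gradient. Hence
\[
\Big|a_0(w,\Lambda w)-\sum_ia_0(L_iw,L_iw)\Big|\le C\kappa\norm[Q]{\nabla w}\norm[Q]{\nabla Lw}\le C_\ell\kappa^{1/2}.
\]

It remains to estimate $\kappa a_\ell(w,\Theta)$. All norms in this paragraph are taken on $Q\cap\{\abs x<10\varrho\}$, where $\norm[H^k]{Lw}\le C_\ell(1+G^{1/2})$ and $\norm[C^2]{Lw}\le C_\ell$. The standard product and composition estimates in $H^k$ give
\[
\norm[L^2]{\nabla^k\Theta-c^{im}L_i\nabla^kL_mw}\le C_\ell(1+G^{1/2}).
\]
In $\int\nabla^kw:c^{im}L_i\nabla^kL_mw$ we integrate $L_i$ by parts, and there is no boundary term. The result is at most $C_\ell(1+G)$ in absolute value. Altogether, for small $\kappa$,
\begin{equation}\label{eq:solidpart}
a_\ell(w,\phi)\ge\tfrac12G-C_\ell\kappa^{1/2}.
\end{equation}

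\subsubsection*{Step 5: Conclusion}

By \eqref{eq:phi},
\[
\abs{\inner[Q]{\partial_tw}\phi}\le C\abs Q^{1/2}+C_\ell\le CT+C_\ell,\qquad\abs{\inner[Q]{\partial_tw}{\partial_t\phi}}\le C_\ell N .
\]
Insert these bounds, \eqref{eq:fluidpart} and \eqref{eq:solidpart} into \eqref{eq:reduced}. We obtain
\[
6S(t)+\frac12\int_0^tG\le CT+C_\ell\big(T^{1/2}+\kappa^{1/2}T\big)+C_\ell\kappa^{1/4}(1+S_*)+\omega .
\]
For small $\kappa$ this gives the first assertion.

Finally, let $y_0'$ be a minimum point of $H$. Then $H\le\min H+C_\ell\abs{y'-y_0'}^2$, and therefore
\[
\log\Big(1+\frac1{\min H}\Big)\le C_\ell\int_{B_{5\varrho}}\frac{dy'}H=C_\ell\frac{\kappa^3S}\nu\le\frac{C_\ell\kappa^{3/2}}\nu\le\frac1\nu .
\]
This is the second assertion. \qed

\section{The unsteady impact problem}\label{sec:impact}

We keep the notation and the conventions of Section~\ref{sec:entropy}. Fix $\zeta\in C_c^\infty(\R^3)$ with $\zeta=1$ on $\{\abs x<3\varrho\}$. We measure the force on the ball by
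\[
F(t):=a_\ell(w(t),\zeta e_3),\qquad\abs F\le C_\ell .
\]
Note that $Y(t/T)$ is the mean of $w_3(t)$ over $Q$, and that $\delta(t/T)=\min H(t)$.

\subsection{Slow time intervals}

Given $M$, we call a time interval $I$ of length one \emph{slow} if
\[
\int_IG\,dt\le M\qquad\text{and}\qquad\int_IN^2\,dt\le M/T .
\]

\begin{proposition}[Convergence to equilibria]\label{prop:slow}
Fix $\ell,\theta,M$. Consider weak solutions with parameters $\kappa_n\to0$, $\nu_n\le\nu_0(\kappa_n)$ and $\rho_{f,n}\le\nu_0(\kappa_n)\nu_n$, and let $I_n$ be slow intervals for them. Then along a subsequence there is an $\ell$-equilibrium $(Y_\infty,v_\infty)$, with gap $H_\infty$ and pressure $p$, such that uniformly for $t\in I_n$
\[
Y(t/T)\to Y_\infty,\qquad F(t)\to\inner p1,\qquad\min H(t)\to\min H_\infty .
\]
Moreover $G(v_\infty)\le\liminf\int_{I_n}G\,dt$. The constant $C_0$ in Definition~\ref{def:equi} depends only on $W,k,Y_0,L$.
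\end{proposition}

\begin{proof}
We omit the index $n$. The shear $x\mapsto(x',x_3-\beta(x'))$ identifies bounded parts of $Q$ with bounded parts of $\Omega$, and it converges smoothly to the identity.

The oscillations of $v$ in $L^6$ and of $Y$ over $I_n$ tend to zero, since $\int_{I_n}N\to0$ and $T\to\infty$. By Lemma~\ref{lem:apriori}, along a subsequence all $v(t)$ with $t\in I_n$ converge to the same limit $v_\infty$. The convergence is weak in $H^k$ and uniform on bounded sets. Likewise $Y\to Y_\infty$.

Since $\abs{\nabla\bar w}\le C\kappa$, we have $\bar w_3\to Y_\infty$ on bounded sets. So \eqref{eq:gap} shows that $H\to H_\infty=Y_\infty+\frac12\abs{x'}^2+v_{\infty,3}(\cdot,0)$ uniformly on $B_{8\varrho}$. By the choice of $\varrho$, the function $H_\infty$ is positive outside $B_\varrho$ and has its minimum in $\overline{B_\varrho}$. Property (1) of Definition~\ref{def:equi} and the bound on $G(v_\infty)$ follow by lower semicontinuity. Property (2) follows from $H>0$.

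It remains to verify (3). Let $\gamma\in C_c^\infty(I_n)$ be a translate of a fixed function with integral one, and let $\varphi\in C_c^\infty(\R^3;\R^3)$. We show that $a_\ell(v_\infty,\varphi)=0$ in two cases.

\emph{Case (a): $\varphi(\cdot,0)=0$ on $B_{2\varrho}$.} Take $\phi=\gamma\,\varphi(x',x_3-\beta)$ and extend its trace by Lemma~\ref{lem:outer}. Then $\cF(\xi)\to0$. The inertial term and the right-hand side of \eqref{eq:reduced} are $O(\int_{I_n}N+\kappa^{1/2})$. Hence $a_\ell(v_\infty,\varphi)=0$.

\emph{Case (b): $\varphi(\cdot,0)=(\psi,-\diver q)$, with $\psi\in C_c^\infty(B_{4\varrho})$ and $q\in C_c^\infty(B_{4\varrho}\cap\{H_\infty>0\})$.} By (a) we may assume that $\varphi$ is supported in $\{\abs x<5\varrho\}$. Near the origin put
\[
\hat\varphi=\varphi(\eta',x_3-\beta),\qquad\phi=\gamma\Big(\hat\varphi+\sum_{i=1}^2\hat\varphi_i\,\sD_i\eta_3\;e_3\Big),
\]
and continue $\phi$ by zero. By \eqref{eq:D},
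\[
\norm[H^k]{\phi-\gamma\varphi}\le c\kappa(1+G^{1/2}),\qquad\norm[H^{k-1}]\phi\le c,\qquad\norm[H^1]{\partial_t\phi}\le c(1+N),
\]
with $c$ independent of $n$.

The trace of $\phi$ is that of the field $\xi$ which Lemma~\ref{lem:film} associates with $\gamma q$ and $\gamma\psi$. On the support of $q$, the function $H$ is bounded below uniformly in $n$. So the lemma applies with a constant independent of $n$, and the leading term in \eqref{eq:film} is at most $c\,\omega$. By Theorem~\ref{thm:entropy}, the right-hand side of \eqref{eq:film} is at most $c\kappa T^{1/2}+c\,\omega$. Thus $\cF(\xi)\to0$, and \eqref{eq:reduced} again gives $a_\ell(v_\infty,\varphi)=0$.

By (a), $a_\ell(v_\infty,\varphi)$ is a distribution acting on $\varphi(\cdot,0)$, supported in $\overline{B_{2\varrho}}$. By (b) with $q=0$, it has only a vertical component $p$. By (b) with $\psi=0$, we have $\nabla p=0$ in $\{H_\infty>0\}$. Finally, $F\to a_\ell(v_\infty,\zeta e_3)=\inner p1$.
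\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection*{Step 1: Existence and absence of contact}

Proposition~\ref{prop:exist} gives a weak solution for a short time. By Lemma~\ref{lem:apriori} and Theorem~\ref{thm:entropy}, the norms of a solution and its distance to the wall are controlled uniformly in $t_*\le LT$. So we can restart it, at almost any time, for a further interval of a fixed length. After finitely many steps we reach $LT$. Assertion (1) is part of Theorem~\ref{thm:entropy}.

\subsubsection*{Step 2: The force is Hertz's force on average}

Let $\epsilon'\in(0,1)$. Take $\ell_0$ from Theorem~\ref{thm:static}, for $\epsilon'$ and the constant $C_0$ of Proposition~\ref{prop:slow}. Fix $\ell\le\ell_0$ and $\theta$, and set
\[
X(t):=\abs{F(t)-F_H(Y(t/T))}+\abs{\delta(t/T)-Y(t/T)_+}\le C_\ell .
\]

Divide $[0,LT]$ into unit intervals and a remainder. By Lemma~\ref{lem:apriori} and Theorem~\ref{thm:entropy}, at most $C_\ell T/M$ of the intervals are not slow. Choose $M=M(\ell,\theta,\epsilon')$ so large that these intervals contribute at most $\epsilon'T$ to $\int X$. For small $\kappa$ the same holds for the remainder.

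For small $\kappa$, every slow interval $I$ of every weak solution satisfies
\[
\sup_IX\le\epsilon'\Big(2+\int_IG\,dt\Big).
\]
Otherwise Proposition~\ref{prop:slow} would produce an $\ell$-equilibrium that violates Theorem~\ref{thm:static}. We sum over the intervals and use Theorem~\ref{thm:entropy} once more. This gives
\begin{equation}\label{eq:X}
\frac1T\int_0^{LT}X\,dt\le C\epsilon',
\end{equation}
with $C$ independent of $\ell$ and $\theta$.

\subsubsection*{Step 3: The balance of momentum}

The function $\phi=(1-\zeta)e_3$ vanishes on $\Gamma_{2\varrho}$, so its trace can be extended by Lemma~\ref{lem:outer}. We have $a_\ell(w,\phi)=-F$. At time $t=sT$,
\[
\inner[Q]{\partial_tw}{e_3}=\frac{\abs Q}TY'(s)=\frac{4\pi}3T\,Y'(s),\qquad\abs{\inner[Q]{\partial_tw}{\zeta e_3}}\le C_\ell .
\]
Hence \eqref{eq:reduced} and \eqref{eq:small} yield, for almost all $s$,
\[
\Big|\frac{4\pi}3\big(Y'(s)+1\big)-\frac1T\int_0^{sT}F\,dt\Big|\le C_\ell\big(T^{-1/2}+\kappa^{1/2}\big)+\omega .
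\]
Together with \eqref{eq:X}, this shows for small $\kappa$ that
\[
\Big|\pi\big(Y'(s)+1\big)-E^*\int_0^sY_-^{3/2}\Big|\le C\epsilon' .
\]
Since $Y(0)=Y_0$ and $\abs Y\le C$, Gronwall's lemma gives $\norm[W^{1,\infty}]{Y-Y_H}\le C\epsilon'$. Then \eqref{eq:X} gives $\int_0^L\abs{\delta-(Y_H)_+}\le C\epsilon'$. The choice $\epsilon'=\epsilon/C$ proves (2) and (3). \qed

\subsection{Remarks}

\begin{remark}[On the mechanism]
If the error terms are dropped, the test in Section~\ref{sec:entropy} reads $2F=6\,\partial_tS+G$. A rigid ball has $G=0$. The whole impulse of the impact is then stored in the entropy of the film, and it is taken back when the ball tries to leave. For an elastic ball, the term $G\ge0$ is the part of the force that is not taken back. It measures how much the deformation varies along the surface. This is consistent with the role that~\cite{GSST22} assigns to the change of shape.
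\end{remark}

\begin{remark}[On the sign of the contact force]
In models of dry contact such as~\cite{CGK24}, the contact force is repulsive by construction. Here no such sign is available for any $\nu>0$. It appears only in Proposition~\ref{prop:rigid}, as a consequence of regularity and of the parabolic shape of the ball.
\end{remark}

\appendix

\section{Existence for short times}

The existence theorem of~\cite{BKS24} is stated for a second-gradient solid in a bounded container. We therefore include a proof for our model. It uses a standard Galerkin method with a moving basis; compare~\cite{DEGL01}.

\begin{proposition}\label{prop:exist}
Let $c_0>0$ be small. Let $\eta_*\in H^k(Q)$ satisfy $\norm[L^\infty]{\nabla\eta_*-I}\le c_0$ and $\min\eta_{*,3}>0$, and let initial velocities in $L^2$ be given. Then a weak solution with these data exists on a time interval whose length is bounded below in terms of the parameters, the norms of the data and $\min\eta_{*,3}$.
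\end{proposition}

\begin{proof}
\emph{A fixed space of unknowns.} Let $\Omega_*=\Omega\setminus\eta_*(\overline Q)$, and let $V_*$ be the space of solenoidal fields in $H^1_0(\Omega_*)$. For $\eta$ close to $\eta_*$ in $C^1$, extend $\eta\circ\eta_*^{-1}-\id$ linearly to a field supported in a fixed compact subset of $\Omega$. Adding the identity gives a diffeomorphism $\Phi_\eta$ of $\Omega$.

Let $\mathcal P_\eta$ be the associated Piola transform. Let $\mathcal B$ be a solenoidal extension operator on $\Omega_*$, constructed as in Lemma~\ref{lem:outer}. Then
\[
\Xi_\eta(\phi,z):=\mathcal P_\eta\Big(\mathcal B\big((\cof\nabla\Phi_\eta)^T\phi\circ\eta_*^{-1}\big)+z\Big),\qquad z\in V_*,
\]
parametrizes the solenoidal $H^1$ fields in the fluid that vanish on the wall and match $\phi$ on the interface. On $\mathbb V=H^{k-2}(Q)\times V_*$ define the mass form
\[
m_\eta\big((\phi,z),(\tilde\phi,\tilde z)\big)=\inner[Q]\phi{\tilde\phi}+\rho_f\inner[\Omega\setminus\eta(Q)]{\Xi_\eta(\phi,z)}{\Xi_\eta(\tilde\phi,\tilde z)} .
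\]
It is positive definite and depends continuously on $\eta\in C^2$.

\emph{Approximation.} Take increasing finite-dimensional spaces $X_n\subset H^k(Q)$ and $V_n\subset V_*$ with dense unions and with $\eta_*\in X_n$. We seek $\eta_n(t)\in X_n$ and $z_n(t)\in V_n$. With $A_n=(\partial_t\eta_n,z_n)$ and $u_n=\Xi_{\eta_n}A_n$, we require
\begin{multline*}
\inner[Q]{\partial_t^2\eta_n}\phi+\inner{DE(\eta_n)+D_2R(\eta_n,\partial_t\eta_n)}\phi\\
+\int_{\Omega\setminus\eta_n(Q)}\rho_f(\partial_tu_n+[\nabla u_n]u_n)\cdot\xi+2\nu\,e(u_n):e(\xi)\,dy=0
\end{multline*}
for all $(\phi,z)\in X_n\times V_n$, where $\xi=\Xi_{\eta_n}(\phi,z)$. The initial velocity is the projection of the data in the kinetic energy product.

This is an ordinary differential equation with mass matrix $m_{\eta_n}$. The interface moves with $u_n$, so testing with $A_n$ gives \eqref{eq:energy} with equality. For small $c_0$, Korn's inequality and interpolation give $\norm[H^{k-2}]b^2\le c\,(R(\eta_n,b)+\norm[Q]b^2)$. Therefore $\eta_n$ is bounded in $L^\infty(H^k)\cap H^1(H^{k-2})$, and $u_n$ is bounded in $L^\infty(L^2)\cap L^2(H^1)$. In particular $\eta_n$ stays close to $\eta_*$ on an interval of the asserted length.

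\emph{Passage to the limit.} Along a subsequence, $\eta_n\to\eta$ in $C^0(H^{k-1})$ and $A_n\rightharpoonup A$ in $L^2(\mathbb V)$. Fix $\tilde A\in X_i\times V_i$. By the equation, the time derivative of $m_{\eta_n}(A_n,\tilde A)$ is bounded in $L^{4/3}$. Hence $m_\eta(A_n-A,\tilde A)\to0$ in $L^2$ in time.

Let $K$ be a bounded set and $\epsilon>0$. By Rellich's theorem and the definiteness of $m_\eta$, there are finitely many such $\tilde A_i$ with
\[
\norm[K\setminus\eta(Q)]{\Xi_\eta B}\le\epsilon\norm[\mathbb V]B+c\sum_i\abs{m_\eta(B,\tilde A_i)}\qquad\text{for all }B\in\mathbb V,
\]
uniformly along the compact trajectory of $\eta$. Taking $B=A_n-A$, we see that $u_n$ converges strongly in $L^2$ on bounded sets. This suffices for the convective term. The elastic and viscous terms are linear in the highest derivatives, so they converge as well.

We obtain \eqref{eq:weak} for the pairs $(\phi,\Xi_\eta(\phi,z))$ with $(\phi,z)$ smooth in time and finite-dimensional. Every test pair is of this form with $z\in L^\infty(V_*)\cap H^1(L^2)$. So \eqref{eq:weak} follows in general by mollification in time and density. Finally, \eqref{eq:energy} follows by lower semicontinuity.
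\end{proof}

\begin{thebibliography}{GSST22}

\bibitem[BF90]{BF90}
F.~Bernis and A.~Friedman.
\newblock Higher order nonlinear degenerate parabolic equations.
\newblock {\em J. Differential Equations}, 83:179--206, 1990.

\bibitem[BKLM]{BKLM}
M.~Bukal, I.~Kukavica, L.~Li, and B.~Muha.
\newblock A global existence result on weak solutions for the 3D Navier--Stokes-plate system with no contact.

\bibitem[BKS24]{BKS24}
B.~Bene\v{s}ov\'a, M.~Kampschulte, and S.~Schwarzacher.
\newblock A variational approach to hyperbolic evolutions and fluid-structure interactions.
\newblock {\em J. Eur. Math. Soc.}, 26, 2024. arXiv:2008.04796.

\bibitem[Bre61]{Bre61}
H.~Brenner.
\newblock The slow motion of a sphere through a viscous fluid towards a plane surface.
\newblock {\em Chem. Eng. Sci.}, 16:242--251, 1961.

\bibitem[\v{C}GK24]{CGK24}
A.~\v{C}e\v{s}\'ik, G.~Gravina, and M.~Kampschulte.
\newblock Inertial evolution of non-linear viscoelastic solids in the face of (self-)collision.
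\newblock {\em Calc. Var. Partial Differential Equations}, 63, 2024. arXiv:2212.00705.

\bibitem[\v{C}KS26]{CKS26}
A.~\v{C}e\v{s}\'ik, M.~Kampschulte, and S.~Schwarzacher.
\newblock Fluid-structure interactions with Navier- and full-slip boundary conditions.
\newblock arXiv:2603.12030, 2026.

\bibitem[DEGL01]{DEGL01}
B.~Desjardins, M.~J. Esteban, C.~Grandmont, and P.~Le~Tallec.
\newblock Weak solutions for a fluid-elastic structure interaction model.
\newblock {\em Rev. Mat. Complut.}, 14:523--538, 2001.

\bibitem[DSH86]{DSH86}
R.~H. Davis, J.-M. Serayssol, and E.~J. Hinch.
\newblock The elastohydrodynamic collision of two spheres.
\newblock {\em J. Fluid Mech.}, 163:479--497, 1986.

\bibitem[FST24]{FST24}
J.~Fara, S.~Schwarzacher, and K.~T\r{u}ma.
\newblock Geometric re-meshing strategies to simulate contactless rebounds of elastic solids in fluids.
\newblock {\em Comput. Methods Appl. Mech. Engrg.}, 422, 2024.

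\bibitem[Gal11]{Gal11}
G.~P. Galdi.
\newblock {\em An Introduction to the Mathematical Theory of the Navier--Stokes Equations}.
\newblock Springer, second edition, 2011.

\bibitem[GH16]{GH16}
C.~Grandmont and M.~Hillairet.
\newblock Existence of global strong solutions to a beam--fluid interaction system.
\newblock {\em Arch. Ration. Mech. Anal.}, 220:1283--1333, 2016.

\bibitem[GLP02]{GLP02}
P.~Gondret, M.~Lance, and L.~Petit.
\newblock Bouncing motion of spherical particles in fluids.
\newblock {\em Phys. Fluids}, 14:643--652, 2002.

\bibitem[GSST22]{GSST22}
G.~Gravina, S.~Schwarzacher, O.~Sou\v{c}ek, and K.~T\r{u}ma.
\newblock Contactless rebound of elastic bodies in a viscous incompressible fluid.
\newblock {\em J. Fluid Mech.}, 942:A34, 2022.

\bibitem[Her82]{Her82}
H.~Hertz.
\newblock \"Uber die Ber\"uhrung fester elastischer K\"orper.
\newblock {\em J. Reine Angew. Math.}, 92:156--171, 1882.

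\bibitem[Hes04]{Hes04}
T.~I. Hesla.
\newblock {\em Collisions of smooth bodies in viscous fluids: A mathematical investigation}.
\newblock PhD thesis, University of Minnesota, 2004.

\bibitem[Hil07]{Hil07}
M.~Hillairet.
\newblock Lack of collision between solid bodies in a 2D incompressible viscous flow.
\newblock {\em Comm. Partial Differential Equations}, 32:1345--1371, 2007.

\bibitem[HT09]{HT09}
M.~Hillairet and T.~Takahashi.
\newblock Collisions in three-dimensional fluid structure interaction problems.
\newblock {\em SIAM J. Math. Anal.}, 40:2451--2477, 2009.

\bibitem[Joh85]{Joh85}
K.~L. Johnson.
\newblock {\em Contact Mechanics}.
\newblock Cambridge University Press, 1985.

\bibitem[Liu26]{Liu26}
Y.~Liu.
\newblock Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam.
\newblock arXiv:2610.22090, 2026.

\bibitem[Ric26]{Ric26}
T.~Richter.
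\newblock Elastic rebound in viscous fluid: an efficient rigid--elastic splitting with an asymptotic gap model.
\newblock arXiv:2611.32010, 2026.

\end{thebibliography}

\end{document}
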